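# Fefferman–Stein theory without doubling: maximal functions, BMO and Riesz transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $-L$ generate a contraction semigroup on $L^1$ of a $\sigma$-finite measure space. We prove that the maximal function and the Littlewood–Paley function of $e^{-t\sqrt L}$ define the same Hardy space $H^1$, with absolute constants. No metric, doubling condition, kernel bound, symmetry or positivity is assumed. In the same generality, the associated BMO space satisfies the John–Nirenberg inequality. As an application, the Riesz transform characterizes $H^1$ on a class of non-doubling manifolds containing $\mathfrak R^n\sharp\mathbb R^m$.

## 1. Introduction

### 1.1. Background and statement of main results

Three facts underlie the real-variable theory of $H^1(\mathbb R^n)$. Maximal functions, square functions and Riesz transforms all define the same space [SW, BGS, FS]. Its dual is BMO [FS]. Functions in BMO are exponentially integrable [JN]. The classical proofs use doubling throughout, and the theory has been extended in two directions.

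*(i) Operators with kernel bounds.* On doubling spaces, Duong and Yan [DY] proved the John–Nirenberg inequality for BMO associated to an operator. Song and Yan [SY] obtained the maximal characterization of $H^1$ under Gaussian bounds.

Chen, Duong, Li, Song and Yan [CDLSY] considered the non-doubling manifold $\mathfrak R^n\sharp\mathbb R^m$, where $\mathfrak R^n=\mathbb R^n\times\mathbb S^{m-n}$. They constructed a BMO space there and proved a John–Nirenberg inequality from explicit kernel estimates. Chen, Li and Yan [CLY] recently compared area integrals and non-tangential maximal functions on manifolds with ends. They ask whether the Riesz transform characterizes the resulting Hardy space [CLY, Remark 12.2].

*(ii) Semigroups without geometry.* For $1<p<\infty$, Stein [St] showed that Littlewood–Paley theory needs only a symmetric Markov semigroup. Endpoint theories were developed by Varopoulos [Va], Mei [M1] and Junge and Mei [JM]. The closest work to ours is Mei's [M2], on dimension-free duality between BMO and Hardy spaces defined by square functions of symmetric Markov semigroups. Coifman and Weiss [CW] treated maximal Hardy spaces for measure-preserving transformations.

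We show that the maximal characterization and the John–Nirenberg inequality require no geometry, and not even Stein's hypotheses.

Throughout, $(X,\mu)$ is $\sigma$-finite and $T_s=e^{-sL}$ is a strongly continuous contraction semigroup on $L^1(X)$. Fix a strongly continuous semigroup $(S_s)$ of positive contractions on $L^1(X)$ with $|T_sf|\le S_s|f|$. One always exists [Ki, Ku], and we take $S_s=T_s$ when $T_s$ is positive. Put
$$
P_t=\int_0^\infty k_t(s)T_s\,ds,\qquad Q_t=\int_0^\infty k_t(s)S_s\,ds,\qquad k_t(s)=\frac{t\,e^{-t^2/4s}}{2\sqrt\pi\,s^{3/2}} .
$$
Thus $P_t=e^{-t\sqrt L}$. For $f\in L^1(X)$ define
$$
f^*=\sup_{t>0}|P_tf|,\qquad g(f)=\Big(\int_0^\infty t\,|\partial_tP_tf|^2\,dt\Big)^{1/2}.
$$
Adjoints refer to the pairing $\int fb\,d\mu$. We extend $Q_t^*$ to nonnegative measurable functions by monotone convergence. We extend $P_t^*$ by truncation to functions $b$ with $Q_t^*|b|<\infty$ a.e.

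**Definition 1.1.** Suppose $Q_t^*|b|<\infty$ a.e. for every $t>0$. For $1\le p<\infty$ set
$$
\|b\|_{*,p}=\sup_{t>0}\big\|Q_t^*\big(|b-P_t^*b|^p\big)\big\|_\infty^{1/p}.
$$
We say that $b\in{\rm BMO}_L$ if $\|b\|_{*,1}<\infty$.

For symmetric Markov semigroups $P_t^*=Q_t^*=P_t$, and $\|b\|_{*,2}$ is one of the norms studied in [JM]. On $\mathfrak R^n\sharp\mathbb R^m$, the estimates of [CDLSY, Section 3] bound $\|b\|_{*,1}$ by the norm introduced there.

**Theorem 1.2.** *Let $f\in L^1(X)$. The following hold with absolute constants.*

(i) *We have $f^*\in L^1$ if and only if $g(f)\in L^1$. In that case $f_\infty=\lim_{t\to\infty}P_tf$ exists in $L^1$, and*
$$
\|f^*\|_1\approx\|g(f)\|_1+\|f_\infty\|_1 .
$$

(ii) *If $P_tf\to0$ in $L^1$ as $t\to\infty$, then*
$$
\|f^*\|_1\approx\sup\Big\{\Big|\int fb\,d\mu\Big|:\ b\in L^\infty,\ \|b\|_{*,2}\le1\Big\}.
$$

The term $f_\infty$ vanishes if the semigroup has no nonzero fixed vector in $L^1$.

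**Theorem 1.3.** *There are absolute constants $c,C>0$ such that $\|b\|_{*,p}\le Cp\|b\|_{*,1}$ for all $b\in{\rm BMO}_L$ and $1\le p<\infty$. If $\|b\|_{*,1}\le1$, then*
$$
Q_t^*\Big(\exp\big(c\,|b-P_t^*b|\big)\Big)\le2\quad\text{a.e., for every }t>0 .
$$

These theorems apply to every Riemannian manifold, weighted graph and symmetric Dirichlet form. They also cover Schrödinger operators with nonnegative potentials, with or without magnetic fields, and non-symmetric diffusions with an invariant measure. For the Laplacian on $\mathbb R^n$ and for the Ornstein–Uhlenbeck operator, the constants do not depend on the dimension.

We claim no novelty for the duality between $g(f)$ and BMO in the symmetric Markov case, for which see [M2]. Subordination matters here: the heat and Poisson maximal functions can define different Hardy spaces [MMVV].

We turn to Riesz transforms. Let $M$ be a complete connected Riemannian manifold and let $L=\Delta=-\operatorname{div}\nabla$. We assume that there are $\kappa\ge1$ and a $1$-Lipschitz function $\rho:M\to(0,\infty)$ such that
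$$
\operatorname{Ric}\ge-\frac{\kappa}{\rho^2},\qquad \operatorname{div}\nabla\rho\ge\frac1{\kappa\rho}\quad\text{as distributions}.\tag{1.1}
$$
Define the non-tangential maximal function
$$
\mathcal Nf(x)=\sup\big\{|P_tf(y)|:\ d(x,y)<\min(t,\rho(x)/50)\big\}.
$$

**Theorem 1.4.** *Assume (1.1). If $u\in W^{1,2}(M)$ and $f=\sqrt\Delta\,u$, then*
$$
\|f^*\|_1\approx\|\mathcal Nf\|_1\approx\|f\|_1+\|\nabla u\|_1 ,
$$
*with constants depending only on $\kappa$ and $\dim M$.*

*Condition (1.1) holds on every finite connected sum of manifolds $\mathbb R^{n_i}\times N_i$, where $n_i\ge2$ and $N_i$ is closed with $\operatorname{Ric}\ge0$. If all $n_i\ge3$, and in particular on $\mathfrak R^n\sharp\mathbb R^m$ with $m>n\ge3$, then*
$$
\|f^*\|_1\approx\|\mathcal Nf\|_1\approx\|f\|_1+\|\nabla\Delta^{-1/2}f\|_1\qquad\text{for all }f\in L^2(M).
$$

This answers the question of [CLY] for the Hardy space defined by maximal functions. The case $\operatorname{Ric}\ge0$ goes back to the subharmonicity argument of Stein and Weiss [SW]; see Bakry [Ba]. A local version under bounded geometry is due to Meda and Veronelli [MV].

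### 1.2. Structure and main techniques

The usual proofs of Theorem 1.2 use either a mean value inequality for $|P_tf|^q$ with $q<1$, or a covering by tents. Neither is available here.

Instead we use the fact that both $(P_tf)^*$ and $g(P_tf)$ are decreasing in $t$ and also subharmonic. These two properties force such a function to be almost invariant under $Q_t$, with errors that are summable in $L^1$ over all dyadic scales. It is then dominated by a summable family of Poisson averages (Lemma 3.1). These averages replace tents, and each of them is a weight for which $L^2$ theory holds.

The weighted Cauchy–Schwarz argument in Section 3 descends from [FS] and from the martingale inequalities of Davis and Garsia [Da, Ga]. The monotonicity of $Q_t/t$ was used for endpoint estimates in [M1, JM].

Section 2 contains the weighted estimates. Theorems 1.2, 1.3 and 1.4 are proved in Sections 3, 4 and 5 respectively.

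## 2. Preliminaries on weights and atoms

In Sections 2–4 all constants are absolute. We use the convention $0/0=0$. Suprema in $t$ may be taken over the rationals.

The formula for $k_t$ gives $k_t\le(t/r)k_r$ for $r\le t$, and $|t^j\partial_t^jk_t|\le Ck_{t/2}$ for $j=1,2$. Hence
$$
|P_tf|\le Q_t|f|\le\frac trQ_r|f|\quad(r\le t),\qquad |t^j\partial_t^jP_tf|\le CQ_{t/2}|f|.\tag{2.1}
$$
The same bounds hold for the adjoints. If $w\ge0$ and $h=0$ on $\{w=0\}$, the Cauchy–Schwarz inequality for positive operators gives
$$
|T_sh|^2\le S_s(|h|^2/w)\,S_sw,\qquad |P_th|^2\le Q_t(|h|^2/w)\,Q_tw.\tag{2.2}
$$

A *weight at scale $T$* is a function $w=Q_T\nu$ with $\nu\ge0$ and $\|\nu\|_1\le1$. It satisfies $\|w\|_1\le1$ and, by (2.1),
$$
Q_sw\le(1+s/T)\,w.\tag{2.3}
$$

We use two standard theorems.

* **Maximal ergodic theorem** [DS, Section VIII.7]. Let $(U_s)$ be a strongly continuous semigroup of positive contractions on $L^1$ that also contracts $L^\infty$. Then $\phi\mapsto\sup_s\frac1s\int_0^sU_r|\phi|\,dr$ has norm at most $Cp'$ on $L^p$ for $1<p\le2$.
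* **Quadratic estimate** [Mc]. Let $(U_s)$ be a strongly continuous contraction semigroup on a Hilbert space with $\|s\partial_sU_s\|\le C_0$. Then $\int_0^\infty s\|\partial_sU_sh\|^2ds\le C(C_0)\|h\|^2$. This is McIntosh's theorem for an m-accretive operator that is sectorial of angle less than $\pi/2$.

**Lemma 2.1.** *Let $w$ be a weight at scale $T$. Let $h=0$ on $\{w=0\}$, let $\beta\in L^\infty$, and let $1<p\le2$. Then*
$$
\Big\|w^{-1}\sup_{s\le2T}|P_sh|\Big\|_{L^p(w)}\le Cp'\|h/w\|_{L^p(w)},\tag{2.4}
$$
$$
\int_0^{16T}\!\!\int s\,\frac{|\partial_sP_sh|^2}{w}\,d\mu\,ds\le C\int\frac{|h|^2}{w}\,d\mu,\qquad
\int_0^{16T}\!\!\int s\,|\partial_sP_s^*\beta|^2w\,d\mu\,ds\le C\int|\beta|^2w\,d\mu.\tag{2.5}
$$

*Proof.* By (2.3), the semigroup $\phi\mapsto e^{-s/T}w^{-1}Q_s(w\phi)$ contracts both $L^1(w)$ and $L^\infty(w)$. By (2.1), $Q_s\le\frac4s\int_{s/2}^sQ_r\,dr$. So (2.4) follows from the maximal ergodic theorem.

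Let $\mathcal H=L^2(w^{-1})$. By (2.2) and (2.3), both $P_s$ and $Q_s$ have norm at most $(1+s/T)^{1/2}$ on $\mathcal H$. Thus $U_s=e^{-s/T}P_s$ is a contraction semigroup on $\mathcal H$. It is strongly continuous, by dominated convergence on the dense set of functions bounded by a multiple of $w$. By (2.1), $\|s\partial_sU_s\|\le C$.

Apply the quadratic estimate to $U_s$ and to its adjoint, which is $e^{-s/T}P_s^*$ on $L^2(w)$. Since $\partial_sP_s=e^{s/T}(\partial_sU_s+U_s/T)$, we obtain (2.5). $\square$

For $1<p\le\infty$, a *$p$-atom* is a function $a=h-P_Th$, where $\|h/w\|_{L^p(w)}\le1$ for some weight $w$ at scale $T$, and $h=0$ on $\{w=0\}$. Then $\|h\|_1\le1$, and $P_ta\to0$ in $L^1$ by (2.1). For $\phi\ge0$, the supremum of $\int\phi w\,d\mu$ over weights at scale $T$ equals $\|Q_T^*\phi\|_\infty$. Therefore
$$
\|b\|_{*,p'}=\sup\Big\{\Big|\int ab\,d\mu\Big|:\ a\text{ is a }p\text{-atom}\Big\},\qquad b\in L^\infty.\tag{2.6}
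$$

**Lemma 2.2.** *Every $p$-atom with $1<p\le2$ satisfies $\|a^*\|_1\le Cp'$. Every $2$-atom satisfies $\|g(a)\|_1\le C$.*

*Proof.* For $t\le T$, use Hölder's inequality with $\|w\|_1\le1$, followed by (2.4) or (2.5). For the second assertion, note that $\|a\|_{L^2(w^{-1})}\le C$.

For $2^iT\le t\le2^{i+1}T$ with $i\ge0$, write $P_ta=-\int_t^{t+T}\partial_sP_sh\,ds$. By (2.1),
$$
|P_ta|+|t\partial_tP_ta|\le C2^{-i}Q_{2^{i-1}T}|h| .
$$
The $L^1$ norms of the right-hand sides are summable in $i$. $\square$

For $k\in\mathbb Z$ set $Y_k=P_{2^{k+2}}$, so that $Y_{k+1}=Y_k^2$. Define
$$
D_k=Y_k-Y_k^2,\qquad \Psi_k=(3+4Y_k+2Y_k^2)D_k,\qquad \Phi_k=3Y_k^2-2Y_k^3 .
$$
Expanding the polynomials gives the reproducing formula
$$
\Phi_k-\Phi_{k+1}=\Psi_kD_k.\tag{2.7}
$$

**Lemma 2.3.** *If $b\in L^\infty$ and $w$ is a weight at scale $T=2^j$, then*
$$
\sum_{k\le j}\int|\Psi_k^*b|^2w\,d\mu\le C\|b\|_{*,2}^2 .
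$$

*Proof.* We first show that
$$
\|\partial_sP_s^*b\|_\infty\le Cs^{-1}\|b\|_{*,1}.\tag{2.8}
$$
The identity $I-P_s^*=(I+P_{s/2}^*)(I-P_{s/2}^*)$ gives $Q_{s/2}^*|b-P_s^*b|\le2\|b\|_{*,1}$. Write $\dot P_s^*=\partial_sP_s^*$. By (2.1),
$$
\|\dot P_s^*b-\dot P_{2s}^*b\|_\infty=\|\dot P_s^*(b-P_s^*b)\|_\infty\le Cs^{-1}\|b\|_{*,1}.
$$
Sum this over the times $2^is$, $i\ge0$. Since $\|\dot P_R^*b\|_\infty\le C\|b\|_\infty/R\to0$, we get (2.8).

The operator $\Psi_k$ is a combination of $Y_k,\dots,Y_k^4$ whose coefficients sum to zero. Hence
$$
\Psi_k=\int_{4\cdot2^k}^{16\cdot2^k}\theta_k(s)\,\partial_sP_s\,ds\qquad\text{with }|\theta_k|\le C .
$$
Write $b=\beta+P_T^*b$. By (2.5), the contribution of $\beta$ to the sum is at most $C\int|\beta|^2w\,d\mu\le C\|b\|_{*,2}^2$. By (2.8), $\|\Psi_k^*P_T^*b\|_\infty\le C2^{k-j}\|b\|_{*,1}$. Finally, $\|b\|_{*,1}\le\|b\|_{*,2}$. $\square$

## 3. The maximal characterization: proof of Theorem 1.2

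Call a family $v(t)$, $t\ge0$, of nonnegative $L^1$ functions *admissible* if
$$
v(t+s)\le\min\{v(t),\,Q_sv(t)\}\qquad(t\ge0,\ s>0).
$$
If $f^*\in L^1$, then $v(t)=(P_tf)^*$ is admissible.

If $g(f)\in L^1$, then $v(t)=g(P_tf)$ is admissible. It decreases because
$$
g(P_tf)^2=\int_t^\infty(s-t)\,|\partial_sP_sf|^2\,ds.\tag{3.1}
$$
The other inequality is $|P_s\vec h|\le Q_s|\vec h|$ for functions with values in a separable Hilbert space. This follows by testing against a countable dense set of unit vectors.

For an admissible family put
$$
v_k=v(2^k),\qquad w_k=Q_{2^k}v_k,\qquad \delta_k=\|v_k\|_1-\|v_{k+1}\|_1 .
$$
Then $\sum_k\delta_k\le\|v(0)\|_1$. Both $v_k$ and $w_k$ dominate $v_{k+1}$, and $\|w_k\|_1\le\|v_k\|_1$. Hence
$$
\|v_k-v_{k+1}\|_1=\delta_k,\qquad\|w_k-v_{k+1}\|_1\le\delta_k,\qquad\|v_k-Q_{2^k}v_k\|_1\le2\delta_k.\tag{3.2}
$$

**Lemma 3.1.** *Let $v$ be admissible and let $J\in\mathbb Z$. There are functions $\nu_j\ge0$, $j\le J$, such that*
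$$
w_k\le\sum_{j=k}^JQ_{2^j}\nu_j\quad(k\le J),\qquad\sum_{j\le J}\|\nu_j\|_1\le4\|v(0)\|_1 .
$$

*Proof.* We have $w_j-w_{j+1}=Q_{2^j}(v_j-Q_{2^j}v_{j+1})$. Take $\nu_j=|v_j-Q_{2^j}v_{j+1}|$ for $j<J$, and $\nu_J=v_J$. The first assertion follows by telescoping. By (3.2), $\|\nu_j\|_1\le3\delta_j$ for $j<J$. $\square$

**Lemma 3.2.** *For either of the two admissible families above,*
$$
\sum_{k\in\mathbb Z}\int\frac{|D_kf|^2}{w_k}\,d\mu\le C\|v(0)\|_1 .
$$

*Proof.* Write $t=2^k$, so that $D_k=P_{4t}-P_{8t}$.

**Case I:** $v(0)=g(f)$. By the Cauchy–Schwarz inequality and (3.1),
$$
|D_kf|^2\le4t\int_{4t}^{8t}|\partial_sP_sf|^2ds\le2(v_{k+1}^2-v_{k+2}^2)\le4w_k(v_{k+1}-v_{k+2}).
$$
After division by $w_k$, the sum telescopes.

**Case II:** $v(0)=f^*$. Put $u_k=P_{2^k}f$ and $I_k=\int|u_k|^2/v_k\,d\mu$. Then $|u_k|\le v_k$, so $0\le I_k\le\|v(0)\|_1$. Let $c=u_{k+1}/w_k$, a function with $|c|\le1$.

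Since $D_kf=(P_{3t}-P_{7t})u_k$, we have $D_kf=E_1+cE_2$, where
$$
E_1=\int_0^\infty(k_{3t}-k_{7t})(s)\,\big(T_su_k-c\,S_sv_k\big)\,ds,\qquad E_2=(Q_{3t}-Q_{7t})v_k .
$$
We have $|k_{3t}-k_{7t}|\le7k_t$. Apply the Cauchy–Schwarz inequality in $s$ and expand the square, using $P_tu_k=u_{k+1}$ and $Q_tv_k=w_k$. Together with (2.2), this gives
$$
\frac{|E_1|^2}{w_k}\le49\int_0^\infty k_t(s)\frac{|T_su_k-cS_sv_k|^2}{S_sv_k}\,ds
\le49\Big(Q_t\frac{|u_k|^2}{v_k}-\frac{|u_{k+1}|^2}{w_k}\Big).
$$
Since $|u_{k+1}|\le v_{k+1}\le w_k$,
$$
\frac{|u_{k+1}|^2}{v_{k+1}}-\frac{|u_{k+1}|^2}{w_k}\le w_k-v_{k+1}.
$$
By (3.2), it follows that
$$
\int\frac{|E_1|^2}{w_k}\,d\mu\le49\,(I_k-I_{k+1}+\delta_k).
$$

Next, $|E_2|\le7w_k$, and $E_2=(Q_{3t}+Q_{4t}+Q_{5t}+Q_{6t})(v_k-Q_tv_k)$. Hence (3.2) gives
$$
\int\frac{|E_2|^2}{w_k}\,d\mu\le7\|E_2\|_1\le56\,\delta_k .
$$
Summing over $k$ proves the lemma. $\square$

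Set $N(f)=\min\{\|f^*\|_1,\|g(f)\|_1\}$.

**Proposition 3.3.** *For $f\in L^1$, $b\in L^\infty$ and integers $m\le J$,*
$$
\Big|\int(\Phi_m-\Phi_{J+1})f\cdot b\,d\mu\Big|\le CN(f)\|b\|_{*,2}.
$$

*Proof.* We may assume $N(f)<\infty$. Choose the admissible family with $\|v(0)\|_1=N(f)$. By (2.7), the left side is at most
$$
\Big(\sum_{k=m}^J\int\frac{|D_kf|^2}{w_k}\,d\mu\Big)^{1/2}\Big(\sum_{k=m}^J\int|\Psi_k^*b|^2w_k\,d\mu\Big)^{1/2}.
$$
The first sum is at most $CN(f)$, by Lemma 3.2. By Lemmas 3.1 and 2.3, the second is at most
$$
\sum_{j\le J}\ \sum_{k\le j}\int|\Psi_k^*b|^2\,Q_{2^j}\nu_j\,d\mu\le C\|b\|_{*,2}^2\sum_{j\le J}\|\nu_j\|_1\le CN(f)\|b\|_{*,2}^2.\qquad\square
$$

*Proof of Theorem 1.2.* Let $\mathcal S$ be one of the following bounded operators from $L^1$ into a vector-valued $L^1$ space:

* the identity;
* $f\mapsto(P_tf)_{t\in I}$, with values in $\ell^\infty(I)$, where $I$ is finite;
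* $f\mapsto(t\partial_tP_tf)_{\varepsilon<t<R}$, with values in $L^2(dt/t)$.

By Lemma 2.2, $\|\mathcal Sa\|_1\le C$ for all $2$-atoms. If $\Lambda$ is a functional of norm one on the target space, then $b=\mathcal S^*\Lambda$ lies in $L^\infty$, and $\|b\|_{*,2}\le C$ by (2.6). Therefore
$$
\|\mathcal Sf\|_1\le C\sup\Big\{\Big|\int fb\,d\mu\Big|:\ b\in L^\infty,\ \|b\|_{*,2}\le1\Big\}.\tag{3.3}
$$
Apply this to $(\Phi_m-\Phi_J)f$ and use Proposition 3.3. As $m\to-\infty$ we have $\Phi_mf\to f$ in $L^1$, so
$$
\|\mathcal S(f-\Phi_Jf)\|_1\le CN(f)\qquad\text{for all }J.\tag{3.4}
$$

Assume $N(f)<\infty$. For the third choice of $\mathcal S$, (2.1) gives $\mathcal S\Phi_Jf\to0$ as $J\to\infty$. Letting $\varepsilon\to0$ and $R\to\infty$ in (3.4), we get
$$
\|g(f)\|_1\le CN(f)\le C\|f^*\|_1 .
$$

In particular $g(f)\in L^1$, and (3.1) shows that $\|g(P_tf)\|_1\to0$ as $t\to\infty$. Apply (3.4) to $P_tf$ with $\mathcal S$ the identity. By (2.1), $\|\Phi_J(P_tf-f)\|_1\to0$ as $J\to\infty$. Hence
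$$
\limsup_{J\to\infty}\|P_tf-\Phi_Jf\|_1\le C\|g(P_tf)\|_1 .
$$
Thus $P_tf$ is Cauchy in $L^1$ as $t\to\infty$. Its limit $f_\infty$ is fixed by every $P_t$, and $\Phi_Jf\to f_\infty$.

The second choice of $\mathcal S$ in (3.4) now gives $\|(f-f_\infty)^*\|_1\le C\|g(f)\|_1$. Since $(f_\infty)^*=|f_\infty|\le f^*$, part (i) follows.

For (ii), one inequality is (3.3). The other follows from Proposition 3.3 on letting $m\to-\infty$ and $J\to\infty$. $\square$

## 4. The John–Nirenberg inequality: proof of Theorem 1.3

**Case I:** $b\in L^\infty$. Let $p\ge2$ and let $a$ be a $p'$-atom. By Theorem 1.2(ii) and Lemma 2.2,
$$
\Big|\int ab\,d\mu\Big|\le C\|a^*\|_1\|b\|_{*,2}\le Cp\|b\|_{*,2}.
$$
So $\|b\|_{*,p}\le Cp\|b\|_{*,2}$, by (2.6). Hölder's inequality then gives
$$
\|b\|_{*,2}\le\|b\|_{*,1}^{1/3}\|b\|_{*,4}^{2/3}\le C\|b\|_{*,1}^{1/3}\|b\|_{*,2}^{2/3}.
$$
As $b$ is bounded, $\|b\|_{*,2}$ is finite. Hence $\|b\|_{*,2}\le C\|b\|_{*,1}$, and the moment bound follows for all $p\ge1$.

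**Case II:** $b$ is arbitrary, with $\|b\|_{*,1}\le1$. For every $t>0$ we have
$$
\|P_t^*b-P_{2t}^*b\|_\infty\le1,\qquad \|P_t^*b\|_{*,1}\le1 .
$$
Thus, if $\varepsilon<R$ are powers of $2$, the function $P_\varepsilon^*b-P_R^*b$ is bounded and has $\|\cdot\|_{*,1}$ norm at most $2$.

Fix $T>0$, a weight $w$ at scale $T$ and $p\ge2$. Put $\beta=b-P_T^*b\in L^1(w)$. By Case I,
$$
\|P_\varepsilon^*\beta-P_R^*\beta\|_{L^p(w)}\le Cp.\tag{4.1}
$$

We claim that $\|P_R^*\beta\|_\infty\to0$ as $R\to\infty$. Fix $\ell\in\mathbb N$. For $R\ge\ell T$,
$$
\Big\|\sum_{i=0}^{\ell-1}P_{R+iT}^*\beta\Big\|_\infty=\|P_R^*(b-P_{\ell T}^*b)\|_\infty\le1 .
$$
Since $P_T^*\beta$ is bounded, (2.1) shows that $\|P_{R+iT}^*\beta-P_R^*\beta\|_\infty\to0$ for each $i$. Hence $\limsup_R\|P_R^*\beta\|_\infty\le1/\ell$, which proves the claim.

Now let $h/w$ be bounded. As $\varepsilon\to0$, $P_\varepsilon h\to h$ in $L^1$, and $P_\varepsilon h/w$ stays bounded by (2.3). By dominated convergence,
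$$
\int h\,P_\varepsilon^*\beta\,d\mu=\int P_\varepsilon h\cdot\beta\,d\mu\longrightarrow\int h\beta\,d\mu .
$$
Testing (4.1) against such $h$ gives $\|\beta\|_{L^p(w)}\le Cp$. Taking the supremum over $w$ and $T$, we obtain $\|b\|_{*,p}\le Cp$.

The exponential estimate follows by expanding the exponential, since $Q_t^*1\le1$. $\square$

## 5. Riesz transforms on manifolds with ends: proof of Theorem 1.4

In this section $P_t=Q_t=P_t^*=e^{-t\sqrt\Delta}$, and constants depend on $\kappa$ and $\dim M$. We may take all functions to be real.

### 5.1. Local estimates

The curvature bound in (1.1) gives volume doubling at radii below $\rho/2$. It also gives the following two estimates.

First, the Cheng–Yau estimate [CY] on $M\times(0,\infty)$ shows that, for nonzero $\phi\ge0$ in $L^1+L^2$,
$$
|\nabla_{x,t}P_t\phi|\le C\Big(\frac1t+\frac1\rho\Big)P_t\phi.\tag{5.1}
$$

Second, let $s\le\rho(y)/2$. By Laplacian comparison, a decreasing cutoff function $\chi$ of $d(\cdot,y)/s$ satisfies $\operatorname{div}\nabla\chi\ge-Cs^{-2}$. Hence
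$$
e^{-\tau\Delta}1_{B(y,s)}(y)\ge1-C\tau/s^2.\tag{5.2}
$$

**Lemma 5.1.** *Let $u\in W^{1,2}(M)$ and put $\Theta(x)=\rho(x)^{-1}\big(P_{\rho(x)/100}|u|\big)(x)$. Then*
$$
\|\Theta\|_1\le C\|\nabla u\|_1,\qquad P_t(1/\rho)\le C/t\quad(t>0).
$$

*Proof.* Testing (1.1) against $|u|$ gives $\|u/\rho\|_1\le\kappa\|\nabla u\|_1$ for compactly supported Lipschitz $u$. By density, the same holds on $W^{1,1}(M)$. Applying it to $(|u|-\varepsilon)_+$ extends it to all $u\in W^{1,2}(M)$.

By subordination and symmetry, for an absolute constant $c>0$,
$$
\|\Theta\|_1=C\int|u(y)|\int_0^\infty\tau^{-3/2}\,e^{-\tau\Delta}\big(e^{-c\rho^2/\tau}\big)(y)\,d\tau\,d\mu(y).
$$
Split $M$ into $B(y,\rho(y)/2)$ and its complement. By (5.2),
$$
e^{-\tau\Delta}\big(e^{-c\rho^2/\tau}\big)(y)\le C\min\{1,\tau/\rho(y)^2\}.
$$
So $\|\Theta\|_1\le C\|u/\rho\|_1$, which proves the first assertion.

For the second, let $\eta$ be smooth and nondecreasing, with $\eta(s)=s$ for $s\le1$ and $\eta(s)=2$ for $s\ge3$. For $R>0$ put $\phi=R\,\eta(\rho/R)$. By (1.1),
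$$
\operatorname{div}\nabla\phi\ge(\kappa\rho)^{-1}-C_1/R .
$$
Thus $\Xi=2R-\phi+C_1\tau/R$ is nonnegative and satisfies $(\partial_\tau+\Delta)\Xi\ge(\kappa\rho)^{-1}$. By the minimality of the heat semigroup,
$$
\int_0^{R^2}e^{-\tau\Delta}(1/\rho)\,d\tau\le\kappa\,\Xi(\cdot,R^2)\le CR .
$$
Using this on the intervals $4^{j-1}t^2<\tau\le4^jt^2$ in the subordination formula gives $P_t(1/\rho)\le C/t$. $\square$

### 5.2. The Riesz transform maps $H^1$ to $L^1$

We prove that $\|\nabla u\|_1\le C\|f^*\|_1$.

Let $w=P_T\nu$, where $0\le\nu\in L^1\cap L^2$ and $\|\nu\|_1=1$. Let $|h|\le w$, and put $v=\int_0^TP_th\,dt$. Then $\sqrt\Delta\,v=h-P_Th$ is an $\infty$-atom. We claim that
$$
\|\nabla v\|_1\le C.\tag{5.3}
$$

Put $V=P_tv$. By (2.1) and (2.3), for $0<t\le T$,
$$
|V|\le CTw,\qquad|\partial_tV|\le Cw,\qquad|\Delta V(T)|\le Cw/T.\tag{5.4}
$$
For a compactly supported Lipschitz function $\psi$ define
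$$
E(t)=\int\psi^2|\nabla V|^2d\mu,\qquad I(t)=\int\psi^2|\partial_tV|^2d\mu,\qquad\mathcal A=\int\big(\psi^2+T^2|\nabla\psi|^2\big)w^2\,d\mu .
$$
Since $\partial_t^2V=\Delta V$, integration by parts gives the Rellich identity
$$
(E-I)'=-4\int\psi\,\partial_tV\,\nabla\psi\cdot\nabla V\,d\mu .
$$
By (5.4), $I\le C\mathcal A$ and $|(E-I)'|\le(E+C\mathcal A)/T$. Gronwall's lemma yields $E(0)\le C(E(T)+\mathcal A)$.

At $t=T$, (5.4) gives
$$
E(T)=\int\big(\psi^2V\Delta V-2\psi V\,\nabla\psi\cdot\nabla V\big)\,d\mu\le C\mathcal A+\tfrac12E(T).
$$
Therefore $\int\psi^2|\nabla v|^2d\mu\le C\mathcal A$.

Now let $\omega=(1+T/\rho)\,w$. By Lemma 5.1, $\int\omega\,d\mu\le C$. By (5.1), $T|\nabla\log\omega|\le C(1+T/\rho)$.

Take $\psi=\chi_R\,\omega^{-1/2}$, where $\chi_R$ increases to $1$ and $|\nabla\chi_R|\le1/R$. Then $\mathcal A\le C\int\omega\,d\mu+CT^2R^{-2}$. Letting $R\to\infty$ gives $\int|\nabla v|^2\omega^{-1}d\mu\le C$. The Cauchy–Schwarz inequality proves (5.3).

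Let $Z$ be a smooth compactly supported vector field with $|Z|\le1$. Put
$$
b_R=-\int_0^RP_t(\operatorname{div}Z)\,dt\in L^\infty .
$$
For $a=\sqrt\Delta\,v$ as above, $\int ab_R\,d\mu=\int Z\cdot\nabla(v-P_Rv)\,d\mu$. The function $P_Rv$ has the same form as $v$, with $h$ and $\nu$ replaced by $P_Rh$ and $P_R\nu$.

These atoms suffice to compute $\|\cdot\|_{*,1}$ in (2.6). So (5.3) gives $\|b_R\|_{*,1}\le C$, and Theorem 1.3 gives $\|b_R\|_{*,2}\le C$.

Suppose $f^*\in L^1$. Since $f=\sqrt\Delta\,u$, we have $P_tf\to0$ in $L^2$, and hence in $L^1$ by domination. Theorem 1.2(ii) gives
$$
\Big|\int Z\cdot\nabla(u-P_Ru)\,d\mu\Big|=\Big|\int fb_R\,d\mu\Big|\le C\|f^*\|_1 .
$$
Let $R\to\infty$ and take the supremum over $Z$. This proves $\|\nabla u\|_1\le C\|f^*\|_1$. Also $|f|\le f^*\le\mathcal Nf$.

### 5.3. The converse estimate

It remains to prove that $\|\mathcal Nf\|_1\le C(\|f\|_1+\|\nabla u\|_1)$. Put
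$$
F=\nabla_{x,t}P_tu,\qquad F_0=(\nabla u,-f),\qquad q=\frac{\dim M}{\dim M+1},\qquad G=|F|^q .
$$
Then $|P_tf|\le|F|$, and $F(\cdot,t)\to F_0$ in $L^2$ as $t\to0$.

Bochner's formula and the refined Kato inequality for harmonic functions give the Stein–Weiss inequality [SW, Ba]
$$
(\operatorname{div}\nabla+\partial_t^2)\,G\ge-\kappa\rho^{-2}G\tag{5.5}
$$
in the sense of distributions.

Fix $B=B(x_0,r)$ with $r=\rho(x_0)/40$. On $4B$ we have $36r\le\rho\le44r$. If $x\in B$ and $(y,t)$ occurs in the definition of $\mathcal Nf(x)$, then $y\in2B$.

**Case I:** $t\ge r$. We use (2.1), and then the Harnack inequality implied by (5.1), to obtain
$$
|P_tf(y)|\le\frac CtP_{t/2}|u|(y)\le\frac CrP_{r/2}|u|(y)\le\frac CrP_{r/2}|u|(x)\le C\Theta(x).
$$

**Case II:** $t<r$. Introduce an extra variable $z\in\mathbb R$. By (5.5), the function $G(y,t)\cosh(\sqrt\kappa\,z/r)$ is subharmonic on $4B\times\mathbb R\times(0,\infty)$. Hence, for $\varepsilon>0$,
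$$
\Big(G(y,t+\varepsilon)\cosh(\sqrt\kappa\,z/r)-\cosh(\sqrt\kappa)\,P_t\big(1_{3B}G(\cdot,\varepsilon)\big)(y)\Big)_+
$$
is subharmonic on $3B\times(-r,r)\times(0,\infty)$. It vanishes continuously at $t=0$, so its extension by zero to $t\le0$ is subharmonic.

We use the mean value inequality of Li and Schoen [LS]. It states that, where $\operatorname{Ric}\ge-Cr^{-2}$, a nonnegative subharmonic function at the centre of a ball of radius $r$ is at most $C$ times its mean over that ball. Applying it and letting $\varepsilon\to0$, we get
$$
G(y,t)\le CP_t\big(1_{3B}|F_0|^q\big)(y)+\frac C{r\mu(B)}\int_0^{2r}\!\!\int_{3B}G\,d\mu\,ds.\tag{5.6}
$$

Since $d(x,y)<t$, (5.1) allows us to replace $y$ by $x$ in the first term on the right.

For the second term, apply (5.1) to $u_+$ and $u_-$. This gives $|F(\cdot,s)|\le Cs^{-1}P_s|u|$ on $3B$ for $s\le2r$. By (5.2) and subordination, $1_{3B}\le CP_r1_{4B}$. Hence $P_s1_{3B}\le CP_{s+r}1_{4B}\le CP_r1_{4B}$, and by symmetry
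$$
\int_{3B}P_s|u|\,d\mu\le C\int_{4B}P_r|u|\,d\mu\le Cr\int_{4B}\Theta\,d\mu .
$$
Now use Jensen's inequality and $\int_0^{2r}s^{-q}ds\le Cr^{1-q}$. The second term in (5.6) is then at most $C\big(\mu(B)^{-1}\int_{4B}\Theta\,d\mu\big)^q$.

Combining the two cases, for $x\in B$,
$$
\mathcal Nf(x)\le C\Big[\big(1_{3B}|F_0|^q\big)^*(x)\Big]^{1/q}+C\Theta(x)+\frac C{\mu(B)}\int_{4B}\Theta\,d\mu .
$$
The Poisson maximal operator is bounded on $L^{1/q}$ by the maximal ergodic theorem. Therefore
$$
\int_B\mathcal Nf\,d\mu\le C\int_{4B}\big(|F_0|+\Theta\big)\,d\mu .
$$
By the Vitali lemma and local doubling, $M$ is covered by such balls $B$ with the balls $4B$ having bounded overlap. Summing and using Lemma 5.1 completes the proof of the first assertion of Theorem 1.4.

### 5.4. Manifolds with ends

Let $M$ be a finite connected sum of the manifolds $\mathbb R^{n_i}\times N_i$. For large $R$, it consists of a compact domain $K$ and the ends $\{|z|>R\}\times N_i$, where $z\in\mathbb R^{n_i}$.

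Solve $\operatorname{div}\nabla\phi=1$ in $K$ with $\phi=0$ on $\partial K$. Set $\rho=R+\varepsilon\phi$ on $K$, and $\rho=|z|$ on the ends. For small $\varepsilon>0$, the function $\rho$ is positive and $1$-Lipschitz.

We have $\operatorname{div}\nabla\rho=\varepsilon$ inside $K$, and $\operatorname{div}\nabla\rho=(n_i-1)/\rho$ on the $i$th end. The outward normal derivative jumps by $1-\varepsilon\partial_\nu\phi\ge0$ across $\partial K$. Since $\operatorname{Ric}\ge0$ outside $K$, condition (1.1) holds for large $\kappa$.

Finally, suppose that all $n_i\ge3$. The estimates of Grigor'yan and Saloff-Coste [GS] give
$$
\|e^{-\tau\Delta}\|_{1\to\infty}\le C\max\{\tau^{-\dim M/2},\ \tau^{-3/2}\}.
$$
Hence $\|P_t\|_{1\to2}\le Ct^{-3/2}$ for $t\ge1$. If $f\in L^1\cap L^2$, then $u=\int_0^\infty P_tf\,dt$ converges in $L^2$ and satisfies $\sqrt\Delta\,u=f$. So the first assertion applies.

If $f\in L^2\setminus L^1$, all three quantities are infinite. This completes the proof of Theorem 1.4. $\square$
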